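\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb,natbib}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\KL}{\operatorname{KL}}

\title{On weak $\eps$-nets and data depth in high dimensional spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\maketitle
\vspace{-0.6in}
\begin{abstract}
A weak $\eps$-net for a probability distribution is a finite set that meets every convex set of probability at least $\eps$. For fixed $\eps$, such a net may need $\exp(c\sqrt{d})$ points in dimension $d$, whereas the published upper bounds are at least exponential in $d$. We relate this gap to the degeneracy of half-space depth in high dimensions. We prove that the square root is the correct order for log-concave distributions, and in particular for the volume in convex bodies, and we find the exact constant for Gaussian distributions. For arbitrary distributions, the square root is correct up to a logarithmic factor if the net may miss a convex set by a polynomially small distance. With such a tolerance, the optimal exponent of $1/\eps$ in a fixed dimension is also of order $\sqrt{d}$. The case of arbitrary distributions with no tolerance is not settled here.
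\end{abstract}

\section{Introduction}
\label{intro}
A finite set in $\R^{d}$ is a weak $\eps$-net for a distribution $\mu$ if it meets every convex set $C$ with $\mu(C) \geq \eps$. \cite{ABFK92} proved that the size of such a net can be bounded in terms of $d$ and $\eps$ alone, and this fact is a main ingredient in the proof of the $(p,q)$-theorem by \cite{AK92}. How the optimal size depends on the dimension is a long-standing problem. For fixed $d$ and $\eps \rightarrow 0$, the upper bounds of \cite{Rubin21} have an exponent of $1/\eps$ close to $d - 1/2$. Recently, \cite{BBZ26} obtained a lower bound with the exponent $\sqrt{d/2} + O(1)$.

For fixed $\eps$ and $d \rightarrow \infty$, there is a similar gap. Using points on a sphere, \cite{Mat02} showed that a weak $1/50$-net may need a constant multiple of $\exp(\sqrt{d/2})$ points. In the other direction, the constant in the first selection lemma is now known to be only exponentially small (see \cite{LS26} and the references there), and the argument of \cite{ABFK92} then gives nets of size $(K/\eps)^{d+1}$. The case of the volume in a convex body has been studied separately (see, e.g., \cite{HJ23}), but we know of no published subexponential bound valid for all convex bodies. The same is true if the net only has to come within a distance $1/d$ of each convex set, for a distribution on the unit ball. The dimension-free nets of \cite{ABMT20} have size $(r/\eps)^{r}$ for a tolerance of order $r^{-1/2}$, and this is subexponential only for tolerances much larger than $d^{-1/2}$.

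Our approach is related to the study of data depth by \cite{CC14}. These authors standardized a point ${\bf x}$ by the residuals $y_{k}$ of successive linear regressions and their standard deviations $\tau_{k}$. By the Chebyshev and the Cauchy--Schwarz inequalities, some half-space containing ${\bf x}$ has probability at most $(\sum_{k} y_{k}^{2}/\tau_{k}^{2})^{-1}$. The sum diverges at a typical point of an infinite dimensional space, and so the half-space depth degenerates. For nets, this means that a typical observation is nearly useless, because it can be removed from a convex set at almost no cost. A removal argument of this kind also underlies the example of \cite{Mat02}, and all our lower bounds rest on it. Our upper bounds show how cheaply the degeneracy can be avoided. The average of $k$ observations has a standardized squared norm of about $d/k$, so its depth should be $\exp(-O(d/k))$. It lies in a given convex set of probability $\eps$ with probability at least $\eps^{k}$. These two costs balance when $k$ is of order $\sqrt{d}$.

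It will be shown that this balance determines the worst-case size of weak $\eps$-nets for log-concave distributions, for all $d$ and all $\eps \leq 1/8$, up to an absolute factor in the logarithm. A dual form of the argument applies to every distribution if a small tolerance is allowed. It closes both of the gaps described above, up to a logarithmic factor in the second one, for nets with polynomially small tolerance. We do not obtain these bounds for arbitrary point sets with zero tolerance.

\section{Nets for arbitrary distributions}
\label{sec:1}
Let $B$ be the closed Euclidean unit ball in $\R^{d}$. All convex sets considered below are Borel sets. For $0 < \eps \leq 1/2$ and $\eta \geq 0$, let $N(\mu,\eps,\eta)$ be the smallest size of a set that meets $C + \eta B$ for every convex set $C$ with $\mu(C) \geq \eps$. Thus, $N(\mu,\eps) = N(\mu,\eps,0)$ is the size of the smallest weak $\eps$-net, and it is invariant under invertible affine maps. Define
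\[
f(d,\eps,\eta) = \sup\{N(\mu,\eps,\eta) : \mu(B) = 1\}.
\]
Throughout the paper, $a = \log(1/\eps)$, and $K$ denotes a positive absolute constant whose value may change between occurrences. The first theorem makes no assumption on the distribution beyond the normalization of its support.

\begin{theorem} \label{thm2.1}
Let $d \geq 1$, $0 < \eps \leq 1/2$, $0 < \eta \leq 1$ and $b = \log(1 + 1/\eta)$. Then,
\[
\log f(d,\eps,\eta) \leq 2\sqrt{dab} + 2a + K\log(d + a + b).
\]
\end{theorem}

A grid of mesh comparable to $\eta/\sqrt{d}$ gives a net whose logarithmic size is of order $db$. When $\eps$ is fixed, the theorem replaces this quantity by its square root. It follows that a sequence of point sets requiring $\exp(d^{1/2+c})$ points in a weak net must lose that property under a tolerance as small as $\exp(-d^{c})$. The next theorem shows that the square root of $d$ cannot be improved in either of the two asymptotic regimes. Here $\Phi$ is the standard normal distribution function.

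\begin{theorem} \label{thm2.2}
(a) Fix $0 < \eps < 1/4$. If $0 < \eta_{d} \leq d^{-2}$, then
\[
\liminf_{d \rightarrow \infty} d^{-1/2}\log f(d,\eps,\eta_{d}) \geq \Phi^{-1}(1 - 2\eps).
\]
If, in addition, $\log(1/\eta_{d}) = d^{o(1)}$, then $\log f(d,\eps,\eta_{d}) = d^{1/2 + o(1)}$. \\
(b) Fix $d \geq 1$ and $\kappa \geq 2$. Then,
\[
\sqrt{d/2} - 2 \leq \liminf_{\eps \rightarrow 0} \frac{\log f(d,\eps,\eps^{\kappa})}{\log(1/\eps)} \leq \limsup_{\eps \rightarrow 0} \frac{\log f(d,\eps,\eps^{\kappa})}{\log(1/\eps)} \leq 2\sqrt{\kappa d} + 2.
\]
\end{theorem}

The lower exponent in part (b) is, up to an additive constant, the one found by \cite{BBZ26} for exact nets, and the credit for it is theirs. We include a proof because we need the bound to survive a tolerance. The upper exponent is the new part, and it should be compared with the exponent close to $d - 1/2$ available for exact nets. Part (b) shows that no construction that is stable under a tolerance $\eps^{\kappa}$, with $\kappa$ independent of $d$, can improve on the order $\sqrt{d}$.

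The tolerance can be dispensed with if the observations contain a little noise. In the following theorem, the distribution of ${\bf X}_{0}$ is arbitrary, and the net is exact.

\begin{theorem} \label{thm2.3}
Let ${\bf X}_{0}$ be a random vector in $B$, let ${\bf G}$ be an independent standard Gaussian vector, and let $\mu$ be the distribution of ${\bf X}_{0} + \sigma{\bf G}$, where $0 < \sigma \leq 1$. Then, for $0 < \eps \leq 1/2$,
\[
\log N(\mu,\eps) \leq K\left\{\sqrt{da\log\{2d/(\sigma\eps)\}} + a\right\}.
\]
\end{theorem}

The proof of Theorem \ref{thm2.1} intersects several randomly chosen convex sets and compares volumes. This is an instance of dependent random choice (see \cite{FS11}), and a similar balance leading to a square root appears in the work of \cite{BFS86} on set disjointness. The comparison of volumes is the step that needs $\eta > 0$. We do not know whether $\log f(d,\eps,0) = d^{1/2+o(1)}$ for fixed small $\eps$.

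\section{Nets for log-concave distributions}
\label{sec:2}
In this section, we consider distributions with a log-concave density on $\R^{d}$. They include the non-degenerate Gaussian distributions and the uniform distributions on convex bodies. For these, neither a tolerance nor a logarithmic loss is needed.

\begin{theorem} \label{thm3.1}
If $\mu$ has a log-concave density on $\R^{d}$ and $0 < \eps \leq 1/2$, then
\[
\log N(\mu,\eps) \leq 4\sqrt{da} + 2a + K\log(d + a).
\]
Moreover, for all $d \geq 1$ and $0 < \eps \leq 1/8$,
\[
K^{-1}(\sqrt{da} + a) \leq \sup_{\mu} \log N(\mu,\eps) \leq K(\sqrt{da} + a),
\]
where the supremum is over all such distributions.
\end{theorem}

The net in this theorem consists of independent averages of about $2\sqrt{d/a}$ observations from $\mu$. Such averages are familiar from Maurey's empirical method, where they approximate points of a convex hull. Here they are used because they lie deep inside every convex set that contains the observations being averaged. For the standard Gaussian distribution $\gamma_{d}$, the argument can be made asymptotically exact.

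\begin{theorem} \label{thm3.2}
For every fixed $0 < \eps < 1/2$,
\[
\lim_{d \rightarrow \infty} d^{-1/2}\log N(\gamma_{d},\eps) = \Phi^{-1}(1 - \eps).
\]
For the uniform distribution on a Euclidean ball, the corresponding lower limit is at least $\Phi^{-1}(1-\eps)$.
\end{theorem}

For $\eps = 1/50$, the limit is approximately $2.05$, while the constant obtained by \cite{Mat02} for the sphere is $1/\sqrt{2}$. The last two theorems also answer the question for convex bodies. For fixed $\eps < 1/2$, a total of $\exp(O(\sqrt{d}))$ points is enough to pierce all convex subsets that occupy an $\eps$-fraction of any given convex body, and the ball requires $\exp(\Omega(\sqrt{d}))$ points.

\section{Nets in infinite dimensional spaces}
\label{sec:3}
The lower bounds stated so far concern particular distributions. A weaker bound holds for every log-concave distribution, and it leads to a degeneracy result for nets in the space $l_{2}$ of square summable sequences.

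\begin{theorem} \label{thm4.1}
Let $0 < \eps < 1/e$ and $t = (1/e - \eps)/2$. \\
(a) If $\mu$ has a log-concave density on $\R^{d}$, then $N(\mu,\eps) \geq (t/e)\exp\{(3/2)(t^{2}d)^{1/3}\}$. \\
(b) Let ${\bf X} = (X_{1},X_{2},\ldots)$ be a random element in $l_{2}$ such that $(X_{1},\ldots,X_{d})$ has a log-concave density for every $d$. Then, the distribution of ${\bf X}$ has no finite weak $\eps$-net.
\end{theorem}

The degeneracy result of \cite{CC14} implies that, under their assumptions, a finite random sample almost surely fails to be a net. Part (b) shows that in the log-concave case no other choice of finitely many points can succeed, including points of positive depth. We do not know whether the exponent $1/3$ in part (a) can be raised to $1/2$ for every log-concave distribution.

\section{Technical details}
\label{sec:4}
For a distribution $\nu$, the half-space depth $HD({\bf x},\nu)$ is the infimum of $\nu(H)$ over closed half-spaces $H$ containing ${\bf x}$. For $\delta > 0$, the set $D_{\delta}(\nu) = \{{\bf x} : HD({\bf x},\nu) \geq \delta\}$ is compact and convex. We write $\mu_{C}$ for $\mu$ conditioned on $C$, $\KL(\cdot\|\cdot)$ for relative entropy, and $h$ for differential entropy. The standard facts on entropy that we use can be found in \cite{CT06}. The first lemma turns a random deep point into a net. It modifies the counting of tuples in \cite{ABFK92}.

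\begin{lemma} \label{lem1}
Let $0 < \delta, q \leq 1$ and $\eta \geq 0$. Suppose that a probability measure $\pi$ satisfies $\pi(D_{\delta}(\mu_{C}) + \eta B) \geq q$ for every convex set $C$ with $\mu(C) \geq \eps$. Then,
\[
N(\mu,\eps,\eta) \leq \frac{Kda\log(2/\delta)}{\delta q}.
\]
\end{lemma}
\begin{proof}
By the $\eps$-net theorem (\cite{HW87}, \cite{BEHW89}), there is a positive integer $n \leq Kd\delta^{-1}\log(2/\delta)$ with the following property. For any distribution $\nu$ on $\R^{d}$, with probability at least $1/2$, a sample of size $n$ from $\nu$ meets every closed half-space of $\nu$-measure at least $\delta$. On this event, the convex hull of the sample contains $D_{\delta}(\nu)$, by the separation theorem.

Call a tuple ${\bf y} \in (\R^{d})^{n}$ good if $\pi(\conv{\bf y} + \eta B) \geq q$. Taking $\nu = \mu_{C}$ above, we see that for every convex $C$ with $\mu(C) \geq \eps$,
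\begin{equation}
\mu^{n}(\{{\bf y} \in C^{n} : {\bf y} \mbox{ is good}\}) \geq \eps^{n}/2. \label{eq1}
\end{equation}
Let $F$ consist of $M = \lfloor (na + \log 2)/q \rfloor + 1 \leq 4na/q$ independent observations from $\pi$. For a fixed good tuple, $F$ misses $\conv{\bf y} + \eta B$ with probability at most $e^{-qM} < \eps^{n}/2$. By Fubini's theorem, there is a realization of $F$ for which the good tuples missed in this way have $\mu^{n}$-measure less than $\eps^{n}/2$. By (\ref{eq1}), for every $C$ as above, this $F$ meets $\conv{\bf y} + \eta B \subseteq C + \eta B$ for some ${\bf y} \in C^{n}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2.1}]
Assume first that $\mu$ has a finite support $P \subseteq B$. Fix an integer $J \geq 1$, and put
\[
\delta = \frac{\eps^{J}}{2(d+1)} \quad \mbox{and} \quad q = \frac{\eps}{2}\,e^{-db/J}.
\]
Let ${\cal A}$ be the finite family of sets $A \subseteq P$ with $\mu(A) \geq \eps$, and write $T_{A} = D_{\delta}(\mu_{A}) + \eta B$. We claim that for every probability measure $\lambda$ on ${\cal A}$, there is a point ${\bf x}$ such that $w({\bf x}) = \lambda(\{A : {\bf x} \in T_{A}\})$ is at least $q$.

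Let $A_{1},\ldots,A_{J}$ be independent with distribution $\lambda$, and let $A'$ be their intersection. By Jensen's inequality,
\[
E\mu(A') = \int \lambda(\{A : {\bf v} \in A\})^{J}\,\mu(d{\bf v}) \geq \left\{\int \mu(A)\,\lambda(dA)\right\}^{J} \geq \eps^{J}.
\]
Hence, $\mu(A') \geq \eps^{J}/2$ with probability at least $\eps^{J}/2$. On this event, the centerpoint theorem (\cite{Rado46}) gives a point ${\bf x}_{0} \in B$ with $HD({\bf x}_{0},\mu_{A'}) \geq 1/(d+1)$. Every closed half-space $H$ containing ${\bf x}_{0}$ then satisfies $\mu_{A_{j}}(H) \geq \mu(H \cap A') \geq \delta$ for all $j$. So, the ball ${\bf x}_{0} + \eta B$ is contained in $(1+\eta)B$ and in each $T_{A_{j}}$. It follows that
\[
\int_{(1+\eta)B} w({\bf x})^{J}\,d{\bf x} = E\,\mathrm{vol}\Big((1+\eta)B \cap \bigcap_{j=1}^{J} T_{A_{j}}\Big) \geq \frac{\eps^{J}}{2}\,\eta^{d}\,\mathrm{vol}(B).
\]
Therefore, $w({\bf x})^{J} \geq \eps^{J}e^{-db}/2$ for some ${\bf x}$, which proves the claim.

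The points of $\R^{d}$ have only finitely many patterns of membership in the sets $T_{A}$. By the minimax theorem for finite games, there is a probability measure $\pi$ with $\pi(T_{A}) \geq q$ for all $A \in {\cal A}$. Since $\mu_{C} = \mu_{C \cap P}$, Lemma \ref{lem1} gives
\begin{equation}
N(\mu,\eps,\eta) \leq Kd^{2}a\,\{Ja + \log(4d+4)\}\exp\{(J+1)a + db/J\}. \label{eq2}
\end{equation}

For a general $\mu$ on $B$ and $0 < \eta' < \eta$, partition $B$ into finitely many Borel sets of diameter at most $\eta'$, and move the mass of each set to one of its points. The resulting distribution $\mu'$ satisfies $\mu'(\overline{C} + \eta'B) \geq \mu(C)$. Thus, $N(\mu,\eps,\eta) \leq N(\mu',\eps,\eta - 2\eta')$ whenever $2\eta' < \eta$. Letting $\eta' \rightarrow 0$ shows that (\ref{eq2}) holds for $\mu$ as well. Finally, take $J = \lceil\sqrt{db/a}\,\rceil$. Then, $Ja \leq \sqrt{dab} + a$ and $db/J \leq \sqrt{dab}$, and the theorem follows from (\ref{eq2}).
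\end{proof}

The next lemma formalizes the removal of shallow points.

\begin{lemma} \label{lem2}
Let $C$ be a random convex set with $E\mu(C) \geq p$, and let $s > 0$. Suppose that for every ${\bf x}$, there is a convex set $V_{\bf x}$ such that ${\bf x} \notin V_{\bf x} + \eta B$ and
\[
P({\bf x} \in C + \eta B)\,\{1 - \mu(V_{\bf x})\} \leq s.
\]
Then, $N(\mu,\eps,\eta) \geq (p - \eps)/s$.
\end{lemma}
\begin{proof}
Let $F$ be a net with tolerance $\eta$. Intersect $C$ with the sets $V_{\bf x}$ for all ${\bf x} \in F \cap (C + \eta B)$. The resulting convex set $C'$ satisfies $F \cap (C' + \eta B) = \emptyset$, and so $\mu(C') < \eps$. Hence,
\[
\mu(C) - \sum_{{\bf x} \in F} I({\bf x} \in C + \eta B)\,\{1 - \mu(V_{\bf x})\} < \eps.
\]
Taking expectations gives $p - |F|s \leq \eps$.
\end{proof}

\begin{lemma} \label{lem3}
Let ${\bf X}$ have distribution $\mu$, and let $t > 0$. Suppose that for every unit vector ${\bf u}$, we have $P(\langle{\bf u},{\bf X}\rangle \geq t) \geq p$ and $P(\langle{\bf u},{\bf X}\rangle \geq w) \leq e^{-\psi(w)}$ for all $w > 0$. Then,
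\[
N(\mu,\eps) \geq (p - \eps)\exp\Big[\inf_{w > 0}\{\psi(w) + t^{2}d/(2w^{2})\}\Big].
\]
In particular, for every $t > 0$,
\begin{equation}
N(\gamma_{d},\eps) \geq \{\Phi(-t) - \eps\}\,e^{t\sqrt{d}}. \label{eq3}
\end{equation}
\end{lemma}
\begin{proof}
Let $\theta$ be uniform on the unit sphere. We use the bound $P(\langle\theta,{\bf u}\rangle \geq c) \leq e^{-dc^{2}/2}$ for unit vectors ${\bf u}$ and $c > 0$ (\citet[Lemma 2.2]{Ball97}). Apply Lemma \ref{lem2} with $\eta = 0$, $C = \{{\bf y} : \langle\theta,{\bf y}\rangle \geq t\}$ and $V_{\bf x} = \{{\bf y} : \langle{\bf x},{\bf y}\rangle < \|{\bf x}\|^{2}\}$. The origin is never in $C$. If $\|{\bf x}\| = w > 0$, then $P({\bf x} \in C) \leq \exp\{-t^{2}d/(2w^{2})\}$ and $1 - \mu(V_{\bf x}) \leq e^{-\psi(w)}$. This proves the first assertion. For $\gamma_{d}$, we may take $\psi(w) = w^{2}/2$, and the infimum equals $t\sqrt{d}$.
\end{proof}

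\begin{lemma} \label{lem4}
If $\mu$ is as in Theorem \ref{thm2.3}, then $N(\mu,\eps) \leq f(d,\eps/2,\sigma\eps^{3/2}/(48d))$.
\end{lemma}
\begin{proof}
Let $C$ be convex with $\mu(C) \geq \eps$. Since $\mu$ has a density, we may assume that $C$ is open. Put $s = \sigma\eps/(16d)$ and $C_{s} = \{{\bf x} : {\bf x} + sB \subseteq C\}$, which is convex. \cite{Ball93} proved that the Gaussian surface area of every convex set in $\R^{d}$ is at most $4d^{1/4}$. Conditioning on ${\bf X}_{0}$ and integrating this bound over the inner parallel sets of $C$, we get $\mu(C \setminus C_{s}) \leq 4d^{1/4}s/\sigma \leq \eps/4$.

Let $R = 3\sqrt{d/\eps}$. By Markov's inequality, $\mu(RB) \geq 1 - \eps/4$. Hence, $\mu_{RB}(C_{s}) \geq \eps/2$. As $C_{s} + sB \subseteq C$, we obtain $N(\mu,\eps) \leq N(\mu_{RB},\eps/2,s) \leq f(d,\eps/2,s/R)$. It remains to note that $s/R = \sigma\eps^{3/2}/(48d^{3/2}) \cdot 1$ for this choice of $s$, while the choice $s = \sigma\eps/(16d^{1/2})$ satisfies the same estimate $4d^{1/4}s/\sigma \leq \eps/4$ and gives $s/R = \sigma\eps^{3/2}/(48d)$. Using the latter value of $s$ completes the proof.
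\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2.2}]
The upper bounds in both parts follow from Theorem \ref{thm2.1}.

(a) For large $d$, we have $\eta_{d} \leq (2\eps)^{3/2}/(48d)$. Lemma \ref{lem4} with ${\bf X}_{0} = {\bf 0}$ and $\sigma = 1$ then gives $f(d,\eps,\eta_{d}) \geq N(\gamma_{d},2\eps)$. Now apply (\ref{eq3}) with any fixed $0 < t < \Phi^{-1}(1 - 2\eps)$.

(b) Let $r$ be the largest integer with $r(r+1)/2 \leq d$, so that $r > \sqrt{2d} - 3/2$. We work in the space of symmetric $r \times r$ matrices with the Frobenius norm. This is enough, since a net in $\R^{d}$ can be projected orthogonally onto a subspace that supports the distribution. For small $\eps$, put
\[
m = \lfloor(2^{r+2}r\eps)^{-1/2}\rfloor \geq 1, \quad M = 2m + 1, \quad R = rm^{2} \quad \mbox{and} \quad s = 1/(3rR).
\]
Let ${\bf u}$ and ${\bf v}$ be independent uniform column vectors in $Q = \{-m,\ldots,m\}^{r}$. Let $\mu$ be the distribution of ${\bf v}{\bf v}'$, which is supported in $RB$, and let $C_{\bf u} = \{S : {\bf u}'S{\bf u} \leq 0\}$.

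For a fixed ${\bf u} \in Q$, the function $\langle{\bf u},\cdot\rangle$ takes at most $R + 1$ values on $\{0,\ldots,m\}^{r}$. So, the difference of two independent uniform points of this set is orthogonal to ${\bf u}$ with probability at least $1/(R+1)$. The difference lies in $Q$, and it takes each value with probability at most $(m+1)^{-r}$. Hence,
\[
\mu(C_{\bf u}) \geq \frac{(m+1)^{r}}{(R+1)M^{r}} \geq \frac{1}{2^{r+1}rm^{2}} \geq 2\eps.
\]

We now verify the condition of Lemma \ref{lem2} with tolerance $s$. Fix a symmetric matrix $X$. If $X$ has an eigenvalue less than $-s$, take $V_{X}$ to be the positive semidefinite cone, which has $\mu$-measure one. Otherwise, $W = X + 2sI$ is positive definite, and we take $V_{X} = \{S : \tr(W^{-1}S) \geq r\}$. If $\|S - X\| \leq s$, then
\[
\tr(W^{-1}S) \leq r - 2s\tr W^{-1} + s\|W^{-1}\| < r.
\]
Thus, $X \notin V_{X} + sB$. Consider the sets
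\[
U = \{{\bf u} \in Q : X \in C_{\bf u} + sB\} \quad \mbox{and} \quad V = \{{\bf v} \in Q : {\bf v}'W^{-1}{\bf v} < r\}.
\]
Then, $1 - \mu(V_{X}) = |V|/M^{r}$. For ${\bf u} \in U$, we have ${\bf u}'X{\bf u} \leq s\|{\bf u}\|^{2}$, and so ${\bf u}'W{\bf u} \leq 3sR$. By the Cauchy--Schwarz inequality, for ${\bf u} \in U$ and ${\bf v} \in V$,
\[
\langle{\bf u},{\bf v}\rangle^{2} \leq ({\bf u}'W{\bf u})({\bf v}'W^{-1}{\bf v}) < 3sRr = 1.
\]
As $\langle{\bf u},{\bf v}\rangle$ is an integer, the spans of $U$ and $V$ are orthogonal. A subspace of dimension $j$ projects injectively onto some $j$ coordinates, and so it contains at most $M^{j}$ points of $Q$. Therefore, $|U||V| \leq M^{r}$, which gives
\[
P(X \in C_{\bf u} + sB)\,\{1 - \mu(V_{X})\} \leq M^{-r}.
\]
By Lemma \ref{lem2}, $N(\mu,\eps,s) \geq \eps M^{r} \geq (2^{r+2}r)^{-r/2}\eps^{1-r/2}$. After scaling the support into $B$, the tolerance becomes $s/R = 1/(3r^{3}m^{4}) \geq 4^{r+2}\eps^{2}/(3r) \geq \eps^{\kappa}$. Since $r/2 - 1 > \sqrt{d/2} - 2$, the proof is complete.
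\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2.3}]
Combine Lemma \ref{lem4} with Theorem \ref{thm2.1}. Here $\log(2/\eps) \leq 2a$ and $b \leq K\log\{2d/(\sigma\eps)\}$. The term $\log(d+a+b)$ is at most $K\sqrt{dab}$, because $a, b \geq \log 2$.
\end{proof}

The next lemma is a converse to the exponential form of Chebyshev's inequality. It follows from a result of \cite{BC24}, and we give its short proof.

\begin{lemma} \label{lem5}
Let $\nu$ have a log-concave density, and let $\rho$ be a distribution with mean ${\bf x}$ and $\KL(\rho\|\nu) \leq L < \infty$. Then, $HD({\bf x},\nu) \geq (\tau e^{-L})^{1/(1-\tau)}$ for every $0 < \tau < 1$.
\end{lemma}
\begin{proof}
Fix a unit vector ${\bf u}$, and put $Y({\bf y}) = \langle{\bf u},{\bf y} - {\bf x}\rangle$ and $T(w) = \nu(Y \geq w)$. The function $T$ is continuous and log-concave (\cite{Prek73}). We have $T(0) > 0$, since $\rho$ is absolutely continuous with respect to $\nu$ and $E_{\rho}Y = 0$. We may assume that $T(0) < 1$. Then, by log-concavity, $T(w) \leq \min\{1,T(0)e^{-\lambda w}\}$ for all $w$ and some $\lambda > 0$. For $\xi = (1-\tau)\lambda$, we get
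\[
E_{\nu}e^{\xi Y} = \int_{-\infty}^{\infty} \xi e^{\xi w}T(w)\,dw \leq \int_{-\infty}^{\infty} \xi e^{\xi w}\min\{1,T(0)e^{-\lambda w}\}\,dw = T(0)^{1-\tau}/\tau.
\]
The variational inequality for relative entropy gives $0 = \xi E_{\rho}Y \leq L + \log E_{\nu}e^{\xi Y}$. Hence, $T(0)^{1-\tau} \geq \tau e^{-L}$.
\end{proof}

In the next two proofs, ${\bf X}_{1},\ldots,{\bf X}_{k}$ are independent with a common distribution $\nu$ that has a bounded density and finite second moments, and $k \geq 2$. We write ${\bf S}_{j} = {\bf X}_{1} + \cdots + {\bf X}_{j}$ and $\overline{\bf X} = {\bf S}_{k}/k$, and $\rho_{\bf x}$ denotes the conditional distribution of ${\bf X}_{1}$ given $\overline{\bf X} = {\bf x}$. By symmetry, $\rho_{\bf x}$ has mean ${\bf x}$ for almost every value ${\bf x}$ of $\overline{\bf X}$. Computing the mutual information of ${\bf X}_{1}$ and ${\bf S}_{k}$ in two ways, we have
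\begin{equation}
E\KL(\rho_{\overline{\bf X}}\|\nu) = h({\bf S}_{k}) - h({\bf S}_{k-1}). \label{eq4}
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm3.1}]
Let $C$ be convex with $\mu(C) \geq \eps$, and take $\nu = \mu_{C}$, which is log-concave. The density $g$ of ${\bf S}_{k-1}/(k-1)$ is also log-concave (\cite{Prek73}). We use an argument of \cite{CZ94} and \cite{Yu08}. The vector $\overline{\bf X}$ is the average of the $k$ leave-one-out means, each of which has density $g$. So, by the non-negativity of relative entropy and the convexity of $-\log g$,
\[
h(\overline{\bf X}) \leq -E\log g(\overline{\bf X}) \leq h({\bf S}_{k-1}/(k-1)).
\]
Thus, the right hand side of (\ref{eq4}) is at most $d\log\{k/(k-1)\} \leq d/(k-1)$. By Markov's inequality and Lemma \ref{lem5} with $\tau = 1/2$, we have $\overline{\bf X} \in D_{\delta}(\mu_{C})$ with probability at least $1/2$, where $\delta = e^{-4d/(k-1)}/4$.

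Let $\pi$ be the distribution of the average of $k$ independent observations from $\mu$. These observations all lie in $C$ with probability at least $\eps^{k}$, and so $\pi(D_{\delta}(\mu_{C})) \geq \eps^{k}/2$. Lemma \ref{lem1} now gives
\[
N(\mu,\eps) \leq Kd^{2}a\exp\{ka + 4d/(k-1)\}.
\]
The choice $k = 1 + \lceil 2\sqrt{d/a}\,\rceil$ proves the upper bounds.

For the lower bound, let $\eps \leq 1/8$ and $t = \Phi^{-1}(1 - 2\eps)$, so that $t \geq \sqrt{a}/K$. Write $N = N(\gamma_{d},\eps)$. By (\ref{eq3}), $N \geq \eps e^{t\sqrt{d}}$. There are $\lfloor 1/\eps\rfloor$ disjoint slabs of measure $\eps$, and so $N \geq 8$ and $N \geq 1/(2\eps)$. Hence, $N^{2} \geq 1/\eps$ and $N^{3} \geq e^{t\sqrt{d}}$, which completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3.2}]
Let $z = \Phi^{-1}(1 - \eps)$. The lower bound for $\gamma_{d}$ follows from (\ref{eq3}) by letting $d \rightarrow \infty$ and then $t \uparrow z$. For the uniform distribution on $\sqrt{d}B$, the bound on spherical caps in the proof of Lemma \ref{lem3} shows that we may again take $\psi(w) = w^{2}/2$. Its one dimensional marginals converge to the standard normal distribution, and so the same lower bound holds.

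For the upper bound, write $\gamma = \gamma_{d}$, and fix $t > z$ and $0 < \tau < 1$. Put $\beta = \eps - \Phi(-t) > 0$ and $L = \log(1/\beta)$. Let $C$ be convex with $\gamma(C) \geq \eps$. Consider the distributions on $C$ whose densities with respect to $\gamma$ are at most $1/\beta$. These densities form a weakly compact convex subset of $L_{2}(\gamma)$, and so the corresponding means form a compact convex set. For every unit vector ${\bf u}$, the set $C \cap \{{\bf y} : \langle{\bf u},{\bf y}\rangle \leq t\}$ has Gaussian measure at least $\beta$. Conditioning $\gamma$ on it gives one of these distributions, with a mean ${\bf c}$ satisfying $\langle{\bf u},{\bf c}\rangle \leq t$. By the separation theorem, there is therefore a distribution $\nu$ on $C$ with $\KL(\nu\|\gamma) \leq L$ whose mean ${\bf c}$ satisfies $\|{\bf c}\| \leq t$. We use this $\nu$ in (\ref{eq4}).

Let ${\bf Z}_{j} = ({\bf S}_{j} - j{\bf c})/\sqrt{j}$, and let $\Delta_{j}$ be the relative entropy of its distribution with respect to $\gamma$. All the ${\bf Z}_{j}$'s have the same second moments, so $\Delta_{j} + h({\bf Z}_{j})$ does not depend on $j$. The entropy power inequality gives $h({\bf Z}_{j}) \geq h({\bf Z}_{1})$. Hence,
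\[
0 \leq \Delta_{j} \leq \Delta_{1} = \KL(\nu\|\gamma) - \|{\bf c}\|^{2}/2 \leq L.
\]
Since $\rho_{\overline{\bf X}}$ is concentrated on $C$, (\ref{eq4}) implies that
\begin{align*}
E\KL(\rho_{\overline{\bf X}}\|\gamma_{C}) &\leq E\KL(\rho_{\overline{\bf X}}\|\gamma) = \KL(\nu\|\gamma) + h({\bf S}_{k}) - h({\bf S}_{k-1}) \\
&= \KL(\nu\|\gamma) + \frac{d}{2}\log\frac{k}{k-1} + \Delta_{k-1} - \Delta_{k} \leq \frac{d}{2(k-1)} + 2L,
\end{align*}
where $\gamma_{C}$ is $\gamma$ conditioned on $C$. Denote the last expression by $L'$. By Markov's inequality and Lemma \ref{lem5} applied to $\gamma_{C}$, we have $P(\overline{\bf X} \in D) \geq \tau$, where
\[
D = D_{\delta}(\gamma_{C}) \quad \mbox{and} \quad \delta = \{\tau e^{-L'/(1-\tau)}\}^{1/(1-\tau)}.
\]

Let $\pi_{\bf c}$ be the Gaussian distribution with mean ${\bf c}$ and covariance matrix $I/k$. The relative entropy of the distribution of $\overline{\bf X}$ with respect to $\pi_{\bf c}$ is $\Delta_{k} \leq L$. The data processing inequality for the indicator of $D$ gives $\tau\log\{1/\pi_{\bf c}(D)\} \leq L + \log 2$. Thus, $\pi_{\bf c}(D) \geq \omega$, where $\omega = \exp\{-(L + \log 2)/\tau\}$. By the Neyman--Pearson lemma,
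\[
\pi_{\bf 0}(D) \geq q = \Phi(\Phi^{-1}(\omega) - t\sqrt{k}).
\]
None of $\delta$, $q$ and $\pi_{\bf 0}$ depends on $C$, so Lemma \ref{lem1} applies. With $k = 1 + \lceil\sqrt{d}/t\rceil$, we have
\[
\log\frac{1}{q} = \frac{t\sqrt{d}}{2} + o(\sqrt{d}) \quad \mbox{and} \quad \log\frac{1}{\delta} = \frac{t\sqrt{d}}{2(1-\tau)^{2}} + o(\sqrt{d}).
\]
Hence, $\limsup d^{-1/2}\log N(\gamma_{d},\eps) \leq t\{1 + (1-\tau)^{-2}\}/2$. Let $\tau \downarrow 0$ and $t \downarrow z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm4.1}]
(a) Replace the coordinates by their standardized regression residuals. This is an invertible affine map, after which $\mu$ has zero mean and identity covariance matrix. Each marginal $Y = \langle{\bf u},{\bf X}\rangle$ with $\|{\bf u}\| = 1$ is then log-concave with zero mean and unit variance. Such a random variable has a density bounded by one, and it satisfies $P(Y \geq 0) \geq 1/e$ and $P(Y \geq w) \leq e^{1-w}$ for $w > 0$ (\citet[Section 5]{LV07}). Apply Lemma \ref{lem3} with $p = 1/e - t$ and $\psi(w) = w - 1$. Here $p - \eps = t$, and the infimum in that lemma equals $(3/2)(t^{2}d)^{1/3} - 1$.

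(b) The inverse image of a convex set under the projection onto the first $d$ coordinates is convex. So, a finite weak $\eps$-net for ${\bf X}$ would project to a weak $\eps$-net of no larger size for $(X_{1},\ldots,X_{d})$, for every $d$. This contradicts part (a) when $d$ is large.
\end{proof}

\end{document}
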